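# Squarefree values of quintics, and k-free values of polynomials of degree nearly 4k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irreducible integer polynomial of degree $d$ takes $k$-free values with the conjectured density whenever $k\ge2$ and $4k\ge d+\frac52\log d$. We also prove that every irreducible quintic takes squarefree values with the conjectured density. Both results hold for integer arguments, for prime arguments, and over Helfgott's predictable tight sets. The ranges previously known were $k\ge(3d+1)/4$ and $k\ge d-2$.

## 1. Introduction

Let $f\in\mathbb Z[x]$ be irreducible over $\mathbb Q$, of degree $d$, and let $k\ge2$. One expects the density of $n$ with $f(n)$ free of $k$th powers to be the product of the local densities. Granville [Gr] showed that the $abc$ conjecture settles this problem.

**Known unconditional results.** Hooley [Ho] proved the case $k=d-1$. The main theorem of Helfgott [He1] treats $k\ge d-1$ for arguments in a "predictable, tight" set, such as the primes, under an entropy condition on the Galois group. For primes that condition was removed by Browning [Br], Helfgott [He2] and Reuss [Re]. For smaller $k$, the density is known in these ranges:

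- $k\ge(\sqrt2-\frac12)d$ (Nair [Na]), $k\ge(3d+2)/4$ (Heath-Brown [HB2]) and $k\ge(3d+1)/4$ (Browning [Br], using work of Salberger);
- $k\ge(5d+3)/9$, for binomials $x^d+c$ only (Heath-Brown [HB3]);
- $k=d-2$ for $4\le d\le8$, which includes squarefree values of quartics (OpenAI [OA], 2026).

**New results.** Call a pair $(d,k)$ with $k\ge2$ *admissible* if
$$4k\ge d+\tfrac52\log d\qquad\text{or}\qquad(d,k)=(5,2).$$

**Theorem 1.** *Let $(d,k)$ be admissible and let $f$ be irreducible of degree $d$. There is $\delta=\delta(d,k)>0$ such that, for $X,Y\ge1$,*
$$\#\{1\le n\le X:\ p^k\mid f(n)\text{ for some prime }p>Y\}\ll_{f,k}X/Y+X^{1-\delta}.$$

Let $\nu(m)$ count the roots of $f$ modulo $m$, and let $\nu^*(m)$ count those coprime to $m$.

**Theorem 2.** *Under the same hypotheses there is $\delta'>0$ such that, for every $A>0$,*
$$\#\{n\le X: f(n)\text{ is }k\text{-free}\}=X\prod_p\Big(1-\frac{\nu(p^k)}{p^k}\Big)+O(X^{1-\delta'}),$$
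$$\#\{q\le X\text{ prime}: f(q)\text{ is }k\text{-free}\}=\operatorname{li}(X)\prod_p\Big(1-\frac{\nu^*(p^k)}{p^k-p^{k-1}}\Big)+O_A\Big(\frac X{(\log X)^A}\Big).$$

For example, $q^5+2$ is squarefree for a positive proportion of primes $q$. The admissible range contains all the ranges listed above. The largest degree covered for general $f$ changes as follows.

| $k$ | 2 | 3 | 4 | 5 | 6 | 10 | 100 | $k\to\infty$ |
|---|---|---|---|---|---|---|---|---|
| previously | 4 | 5 | 6 | 7 | 8 | 13 | 133 | $\sim4k/3$ |
| here | 5 | 7 | 10 | 13 | 16 | 31 | 385 | $\sim4k$ |

Let $\mathcal A$ be a set of positive integers, with $\mathcal A(X)$ elements up to $X$. Consider three conditions.

1. Each class $a\bmod m$ has a relative density $\varrho(a,m)$ in $\mathcal A$.
2. For every $\varepsilon>0$, $\mathcal A(X)\ge X^{1-\varepsilon}$ for large $X$.
3. For some $\eta>0$ and all primes $p\le X^\eta$, each class modulo $p^2$ contains $O(\mathcal A(X)p^{-1-\eta})$ elements of $\mathcal A$ up to $X$.

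Helfgott's predictable $(P,\theta)$-tight sets satisfy the first two by definition, and the third by the upper-bound sieve. Here, as in [He1, §5], sieve dimension $\theta$ is taken to give $\prod_{p\in P,\,p<z}(1-1/p)\ll(\log z)^{-\theta}$.

**Theorem 3.** *Let $\mathcal A$ satisfy conditions 1–3 and let $0\ne f\in\mathbb Z[x]$. Suppose each irreducible factor $g$ of $f$ has multiplicity $r_g<k$, and $(\deg g,\lceil k/r_g\rceil)$ is admissible. Then the relative density of $n\in\mathcal A$ with $f(n)$ $k$-free is*
$$\lim_{z\to\infty}\ \sum_{m:\ p\mid m\Rightarrow p\le z}\mu(m)\sum_{a\bmod m^k,\ m^k\mid f(a)}\varrho(a,m^k).$$

This is the conclusion of the main theorem of [He1], which requires $\deg g\le\lceil k/r_g\rceil+1$ and the entropy condition.

**Method and credits.** We factor in a number field, following [Na], [Re] and [OA]. We then use the determinant method of Bombieri–Pila [BP], Heath-Brown [HB1] and Salberger [Sa]. Lemma 4 and Proposition 5 adapt the affine counting theorem of [OA, §3], including its random deletion of auxiliary primes. We prove them because we need a more flexible form. Critical values are used to control curves and surfaces in [OA] as well. The quantity $uv$ below also governs the Coppersmith-type factoring method of [BDH].

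There are two new ingredients. The first is a lower bound for the weighted degree of every relevant subvariety, in every dimension (§5). The second, for quintics, is a determinant estimate that combines real and $\ell$-adic information and imposes no congruence on $n$ (§7).

## 2. Theorem 1 implies Theorems 2 and 3

*Proof of Theorem 2.* For squarefree $m$ we have $\nu(m^k)\ll m^{1/10}$. Let $Y\le X^{1/(2k)}$ and put $\sigma(n)=\sum_{m\le Y,\ m^k\mid f(n)}\mu(m)$.

The function $\sigma$ equals the indicator of "$f(n)$ is $k$-free" unless $m^k\mid f(n)$ for some squarefree $m>Y$. Such an $m$ can be taken to be prime or at most $Y^2$. By Theorem 1 there are $O(XY^{-1/2}+X^{1-\delta})$ such $n\le X$. Expanding the square gives $\sum_{n\le X}\sigma(n)^2\ll X$.

By Cauchy–Schwarz, replacing the indicator by $\sigma$ on any subset of $[1,X]$ costs $O(XY^{-1/4}+X^{1-\delta/2})$. For integer arguments take $Y=X^{1/(2k)}$. For prime arguments take $Y=(\log X)^{4A}$ and apply Siegel–Walfisz. ∎

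*Proof of Theorem 3.* For large $p$, if $p^k\mid f(n)$ then $p^{\lceil k/r_g\rceil}\mid g(n)$ for some $g$. In particular, $n$ lies in $O(1)$ classes modulo $p^2$.

For large fixed $z$, the primes $z<p\le X^\eta$ therefore remove $O(\mathcal A(X)z^{-\eta})$ elements. Larger primes remove $o(\mathcal A(X))$ elements, by Theorem 1 and condition 2. Treat $p\le z$ by inclusion–exclusion. Then let $X\to\infty$, and finally $z\to\infty$. ∎

## 3. Reduction to integer points

Theorem 1 is trivial for $d=1$, so let $d\ge2$. Since $\nu(p^k)\ll1$, the primes $Y<p\le X^{0.99}$ contribute $O(X/Y+X^{0.99})$. Each larger prime contributes $O(1)$.

It therefore suffices to fix $U$ with $U^d\ge X^{0.99}$ and to bound, with a power saving, the number of primes $p\in[U^d,2U^d]$ such that $p^k\mid f(n)$ for some $n\le X$. We may assume $U^k\ll X$.

Let $\vartheta$ be a root of $f$, let $c_0$ be its leading coefficient, and put $K=\mathbb Q(\vartheta)$. For such $p$ and $n$, Dedekind's theorem shows that exactly one prime ideal $\mathfrak p$ above $p$ divides $c_0(n-\vartheta)$, and that it has norm $p$. Hence $\mathfrak p^k\mid c_0(n-\vartheta)$.

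Write $\mathfrak p\mathfrak c=(\beta)$, with $\mathfrak c$ in a fixed set of integral representatives of the ideal classes. By the unit theorem, we may take all conjugates of $\beta$ to have size $\asymp U$. For a fixed positive multiple $c$ of $c_0$, the number $\alpha=c(n-\vartheta)/\beta^k$ is integral. Put $\theta=c\vartheta$ and rename $cn$ as $n$. With subscripts denoting conjugates,
$$\alpha_i\beta_i^k=n-\theta_i\qquad(1\le i\le d).\tag{1}$$

Expand $\alpha$ and $\beta$ in an integral basis. Then (1) defines a variety $V\subset\mathbb A^{2d+1}$ over $\mathbb Q$. It is geometrically irreducible of dimension $d+1$ (see §5). Choosing one point for each prime $p$ gives a set $S\subset V(\mathbb Z)$. Distinct points have distinct primes $p$, and $p$ divides the norm $\mathrm N\beta\ne0$.

Fix a small $\varepsilon>0$ and put $B=X^{1+\varepsilon}$. Let $\rho$ be the least multiple of $\varepsilon/2$ with $U^k\le B^\rho$. For large $X$ we have $0.95k/d\le\rho<1$, so $\rho$ takes finitely many values. Put
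$$u=\frac\rho k,\qquad v=1-\rho,\qquad\omega=\frac1{uv}=\frac1u+\frac kv\ge4k.$$
Then $U\le B^u$ and $X/U^k\le B^v$. Give $n$ weight $1$, the coordinates of $\alpha$ weight $v$, and those of $\beta$ weight $u$. A monomial of weight $T$ is $O_T(B^T)$ on $S$.

It remains to prove $|S|\ll B^{1-\delta_0+O_d(\varepsilon)}$, with $\delta_0>0$ depending only on $d$ and $k$.

## 4. Counting by successive cuts

"Bounded" means bounded in terms of $f,k,\varepsilon$ and any degree bounds already fixed. A polynomial is *small* if it has bounded degree and integer coefficients of size $B^{O(1)}$.

Besides Bézout's theorem, we use three standard facts about an affine variety $Z$ of dimension $h$ and bounded degree.

**(F1)** Its ideal has a Gröbner basis of bounded degree for any term order, and the Nullstellensatz holds with bounded degrees [DS], [Du].

**(F2)** Let $H_Z(T)$ be the dimension of the space of polynomials of weight at most $T$, restricted to $Z$. Then, uniformly in $Z$,
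$$H_Z(T)\sim\operatorname{vol}(Z)\,T^h/h!\qquad(T\to\infty)$$
for a positive number $\operatorname{vol}(Z)$. Indeed, $H_Z$ counts standard monomials for a term order refining the weight. These form a finite union of translated coordinate cones, and by (F1) only finitely many initial ideals occur.

**(F3)** If $Z$ is defined over $\mathbb Q$, its integer points occupy $O(\ell^h)$ classes modulo any prime $\ell$. Indeed, any $h+1$ coordinates satisfy a primitive integer relation of bounded degree. Modulo $\ell$ these relations define a set of dimension at most $h$ and bounded degree.

**Lemma 4.** *Let $W\subset\mathbb A^m$ be $\mathbb Q$-irreducible, of dimension $h$ and bounded degree, with $x_1,\dots,x_h$ algebraically independent on $W$. Let $A$ be a set of integer points of $W$ of size $B^{O(1)}$. There is a small polynomial $\Delta$, not identically zero on $W$, such that for each prime $\ell$ the points $P\in A$ with $\ell\nmid\Delta(P)$ have the following properties.*

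- *Given $x_1,\dots,x_h$ modulo $\ell$, they lie in $O(1)$ classes modulo $\ell$.*
- *On the class of one such point $P_0$, all coordinates are power series over $\mathbb Z_\ell$ in the differences $x_i-x_i(P_0)$, $i\le h$.*

*Proof.* Let the ideal of $W$ be generated in degree at most $D_0$. By Cramer's rule, the polynomials of degree at most $D_0$ vanishing on $A$ have a basis of small polynomials. If one of these does not vanish on $W$, take it as $\Delta$. The assertions are then vacuous.

Otherwise they generate the ideal of $W$. By separability, some $m-h$ of them have a Jacobian $\Delta$, with respect to $x_{h+1},\dots,x_m$, that is not identically zero on $W$. The two assertions follow from Bézout's bound for nonsingular solutions and from the $\ell$-adic implicit function theorem. ∎

Let $\mathcal P$ be the set of primes in $[B^\varepsilon,2B^\varepsilon]$. Let $\pi$ be either the identity or the projection $(n,\alpha,\beta)\mapsto\beta$.

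Call a $\mathbb Q$-irreducible $Z\subset V$ of positive dimension *$t$-cuttable* if there is a small polynomial $\Delta_Z$, not identically zero on $Z$, with this property:

> If $q\ge B^{t+\varepsilon}$ is a product of boundedly many distinct primes of $\mathcal P$, then the points $P\in S\cap Z$ with $\gcd(\Delta_Z(P),q)=1$ and with $\pi(P)$ in a given class modulo $q$ lie on a $\mathbb Q$-hypersurface of bounded degree not containing $Z$.

All bounds are to be uniform over $Z$ of bounded degree. Everything in this section also applies to subsets of $S$.

**Proposition 5.** *Let $t_1\ge\dots\ge t_{d+1}>0$. Suppose every $Z$ of dimension $h\ge1$ is $t_h$-cuttable. Then*
$$|S|\ll B^{t_1+\dots+t_{d+1}+O_d(\varepsilon)}\quad\text{if }\pi=\mathrm{id},\qquad |S|\ll B^{dt_1+O_d(\varepsilon)}\quad\text{if }\pi=\beta.$$

*Proof.* Put $r_{d+2}=0$ and $r_h=\lceil t_h/\varepsilon\rceil+d+2-h$ for $h\le d+1$. Identify a subset of $\mathcal P$ with its product.

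By downward induction on $h$ we construct lists $\mathcal L_h(Q,a)$, indexed by $r_h$-element sets $Q\subset\mathcal P$ and classes $a$ modulo $Q$. Each list has boundedly many $\mathbb Q$-irreducible varieties, of bounded degree and dimension less than $h$. We require:

> $(*)$ For uniformly random $Q$, each $P\in S$ lies on a member of $\mathcal L_h(Q,\pi(P))$ with probability $1-O(1/|\mathcal P|)$.

Start with $\mathcal L_{d+2}=\{V\}$. Given $Q$ of size $r_h$ and a class $a$, let $\mathcal M$ be the union of the lists $\mathcal L_{h+1}(Q',a)$ over all $Q'\subset Q$ of size $r_{h+1}$. Define $\mathcal L_h(Q,a)$ to consist of:

- the members of $\mathcal M$ of dimension less than $h$;
- the components of intersections of two distinct $h$-dimensional members;
- for each $h$-dimensional member $Z$, the components of its intersection with $\Delta_Z=0$, and of its intersection with the hypersurface supplied by cuttability for $(Q,a)$.

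Fix $P$. A nonzero integer $\Delta_Z(P)$ has $O(1)$ prime factors in $\mathcal P$. Moreover, given $Q'$, a further prime of $Q$ is uniform in $\mathcal P\setminus Q'$. So, with probability $1-O(1/|\mathcal P|)$, both of the following hold for every $Q'$:

- $P$ lies on a member of $\mathcal L_{h+1}(Q',\pi(P))$;
- no prime of $Q\setminus Q'$ divides a nonzero $\Delta_Z(P)$, for any $h$-dimensional $Z$ in that list.

Assume this. We are done unless $P$ lies on exactly one member $Z$ of $\mathcal M$, with $\dim Z=h$ and $\Delta_Z(P)\ne0$. In that case $Z$ belongs to the list of every $Q'$. Each prime of $Q$ is omitted by some $Q'$, so $\gcd(\Delta_Z(P),Q)=1$. Hence $P$ lies on the cutting hypersurface. This proves $(*)$.

By averaging there is a chain $Q_{d+2}\subset\dots\subset Q_1$ such that at least half the points of $S$ lie on a member of their list at every level. Count these points. Each class of $\pi(P)$ modulo $Q_1$ contains $O(1)$ of them, which gives the bound for $\pi=\beta$.

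If $\pi=\mathrm{id}$, then by (F3) each class modulo $Q_{h+1}$ splits into $O(B^{\varepsilon h(r_h-r_{h+1})})$ occupied classes modulo $Q_h$. Finally, $\sum_hh(r_h-r_{h+1})=\sum_hr_h$. ∎

Call $Z$ *essential* if it is geometrically irreducible and every $\beta_j$ has a zero on $Z(\mathbb C)$ without vanishing identically. By (1), at a zero of $\beta_j$ we have $n=\theta_j$ and $\beta_i\ne0$ for all $i\ne j$.

**Lemma 6.** *A non-essential $Z$ is $t$-cuttable for every $t$.*

*Proof.* If $Z$ is not geometrically irreducible, its rational points lie in its singular locus. If some $\beta_j$ vanishes identically, then $S\cap Z$ is empty.

Otherwise some $\beta_j$ has no zero on $Z$. By Galois conjugation, neither does $\mathrm N\beta$. So $G\cdot\mathrm N\beta=1$ on $Z$ for some rational polynomial $G$ of bounded degree. The linear system $G(P)\,\mathrm N\beta(P)=1$, for $P\in S\cap Z$, in the coefficients of $G$ is therefore soluble.

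By Cramer's rule it has a solution with a common denominator of size $B^{O(1)}$. Every $\mathrm N\beta(P)$ divides this denominator. The points have distinct primes $p\ge X^{0.99}$, so $|S\cap Z|=O(1)$. ∎

Call $Z$ a *cylinder* if $n$ is transcendental over $\mathbb C(\beta_1,\dots,\beta_d)$ in $\mathbb C(Z)$. An essential cylinder has dimension at least $2$.

**Lemma 7.** *Let $Z$ be essential, of dimension $h$.*

*(a) If $\pi=\mathrm{id}$, or if $\pi=\beta$ and $Z$ is not a cylinder, then $Z$ is $\operatorname{vol}(Z)^{-1/h}$-cuttable.*

*(b) If $\pi=\beta$ and $Z$ is a cylinder, then $Z$ is $t$-cuttable with*
$$t=\frac{h^2}{h^2-1}\Big(\frac h{v\operatorname{vol}Z}\Big)^{1/(h-1)}.$$

*Proof.* Choose $N=H_Z(T)$ monomials independent on $Z$, greedily by weight. Their total weight is $\sim\frac h{h+1}NT$. The determinant of their values at any $N$ points of $S$ is thus an integer of size $O_T(B^{(h/(h+1)+o(1))NT})$. Here $o(1)$ refers to $T\to\infty$, and $T$ is fixed before $B\to\infty$.

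If this determinant always vanishes on the points in question, some nontrivial combination of the monomials gives the required hypersurface.

(a) Take $\Delta_Z$ from Lemma 4, and first let $\pi=\mathrm{id}$. For $\ell\mid q$, expand each column as a power series in $h$ variables divisible by $\ell$. A nonzero term in the multilinear expansion of the determinant uses $N$ distinct monomials in these variables. Their degrees total at least $(\frac h{h+1}+o(1))Ns$, where $s^h/h!=N$. The determinant is divisible by $q$ to this power. Since $s\sim\operatorname{vol}(Z)^{1/h}T$, it vanishes for large $T$.

If $\pi=\beta$ and $Z$ is not a cylinder, choose $x_1,\dots,x_h$ in Lemma 4 among the coordinates of $\beta$. A class of $\beta$ then splits into $O(1)$ full classes, and we take the union of their hypersurfaces.

(b) Apply Lemma 4 to the closure of $\pi(Z)$, which has dimension $h-1$, and multiply $\Delta$ by $\mathrm N\beta$. Since $\alpha=(n-\theta)/\beta^k$, each column expands over $\mathbb Z_\ell$ in terms $n^jy^{\mathbf r}$. Here $j\le T/v$, and $y$ consists of $h-1$ variables divisible by $\ell$.

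The valuation of the determinant is at least $(\frac{h-1}h+o(1))Ns$, where $(T/v)s^{h-1}/(h-1)!=N$. Thus $s\sim(v\operatorname{vol}(Z)/h)^{1/(h-1)}T$, and the claim follows. ∎

## 5. Lower bounds for volumes

We work over $\mathbb C$, in the coordinates $n,\alpha_i,\beta_i$. This linear change preserves weights. For $I\subset\{1,\dots,d\}$ put
$$R_I=\mathbb C[n,\alpha_i,\beta_i:i\in I]/(\alpha_i\beta_i^k-n+\theta_i:i\in I),\qquad V_I=\operatorname{Spec}R_I.$$
For $m\in\mathbb Z$ write $m^\pm=\max(\pm m,0)$, and set
$$\phi_i(m)=\alpha_i^e\beta_i^{m+ke},\qquad e=\lceil m^-/k\rceil.$$
This monomial has weight $um^++(v/k)m^-+O(1)$.

The products $n^j\prod_{i\in I}\phi_i(m_i)$ span $R_I$. In $\mathbb C[n,\beta_i^{\pm1}]$ we have $\phi_i(m)=(n-\theta_i)^e\beta_i^m$, so these products have distinct leading monomials. They are therefore a basis, and $R_I$ embeds in $\mathbb C[n,\beta_i^{\pm1}]$.

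Let $\deg$ be the weighted degree on that ring, with $\deg n=1$ and $\deg\beta_i=u$. It is additive on products. For $F\in R_I$, it equals the largest weight of a basis element occurring in $F$. There are $\omega T+O(1)$ integers $m$ for which $\phi_i(m)$ has weight at most $T$. Hence
$$\operatorname{vol}V_I=\omega^{|I|}.$$

We also use the following observation. If a coordinate projection $Z\to W$ is dominant and generically finite of degree $e$, then $\operatorname{vol}Z\ge e\operatorname{vol}W$. To see this, choose a basis of $\mathbb C(Z)/\mathbb C(W)$ consisting of polynomials.

**Lemma 8.** *Let $W\subset V_I$ be irreducible of dimension $h=|I|$. Its ideal has one generator $G$, and $\operatorname{vol}W=\omega^h\deg G$. If the $\beta_i$, $i\in I$, are algebraically independent on $W$, then $\deg G\ge v$. Otherwise $G$ is a polynomial in the $\beta_i$, and $\deg G\ge u$.*

*Proof.* The ring $R_I/(\beta_i)=\mathbb C[\alpha_i,\beta_j^{\pm1}:j\ne i]$ is a domain. Inverting all the $\beta_i$ gives a factorial ring. By Nagata's criterion $R_I$ is factorial, so the ideal is principal.

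Thus $H_W(T)=H_{V_I}(T)-H_{V_I}(T-\deg G)$. Summing over $T,\ T-\deg G,\dots$ gives the volume.

In the first case $G\notin\mathbb C[\beta]$, so it contains a basis element involving $n$ or some $\alpha_i$. In the second case $G$ divides a nonzero element of $\mathbb C[\beta]$. It then has degree zero in $n$, and so lies in $\mathbb C[\beta]$. ∎

Let $Z$ be essential and let $j\in J\subset\{1,\dots,d\}$. Let $Z_J$ be the closure of the image of $Z$ under $(\beta_i)_{i\in J}$. It has a point where $\beta_j=0$ and the other coordinates are nonzero. Take a component of $\{\beta_j=0\}$ through this point, and a divisor above it on the normalisation. We obtain:

> **(D)** There is a discrete valuation of $\mathbb C(Z_J)$ with $\operatorname{ord}\beta_j>0$ and $\operatorname{ord}\beta_i=0$ for $i\in J\setminus\{j\}$. The residues of these $\beta_i$ generate a field of transcendence degree $\dim Z_J-1$.

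**Proposition 9.** *Let $Z$ be essential, of dimension $h$.*

*(a) If $Z$ is not a cylinder, then $\operatorname{vol}Z\ge v\omega^h$.*

*(b) If $Z$ is a cylinder, then $\operatorname{vol}Z\ge\omega^{h-1}\big(1+(d+1-h)\rho/v\big)$.*

*(c) Let $h=1$. If $k=2$, then $\operatorname{vol}Z\ge\min(4/\rho,\,d+1,\,5.8)$. If $k\ge3$ and $d\ge4$, then $\operatorname{vol}Z\ge\min(2k/\rho,\,2.9k)$.*

*Proof.* (a) Choose $I$ so that $(\beta_i)_{i\in I}$ is a transcendence basis of $\mathbb C(Z)$. Project to $V_I$ and apply Lemma 8.

(b) We add one index at a time, as in deletion–contraction for hyperplane arrangements. Put $g=h-1$, and number the conjugates so that $\beta_1,\dots,\beta_g$ are algebraically independent. Let $W_j$ be the closure of the image of $Z$ in $V_{\{1,\dots,j\}}$. Then $\operatorname{vol}W_g=\omega^g$. It suffices to show that, for $j>g$,
$$\operatorname{vol}W_j\ge\operatorname{vol}W_{j-1}+\omega^g\rho/v.$$

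Take the valuation (D) for $J=\{1,\dots,j\}$. Extend it to $\mathbb C(Z_J)(n)$ by the Gauss valuation, so that the residue of $n$ is transcendental. Every polynomial function on $W_{j-1}$ has nonnegative order, while $\operatorname{ord}\phi_j(-r)=-r\operatorname{ord}\beta_j$.

Choose $I\subset\{1,\dots,j-1\}$ of size $g$ such that the residues of the $\beta_i$, $i\in I$, have transcendence degree $g-1$. Reduction of $R_I$ to the residue field defines a subvariety $W'\subset V_I$ of dimension $g$. By Lemma 8, $\operatorname{vol}W'\ge u\omega^g$.

For each $r\ge1$, multiply $\phi_j(-r)$ by a maximal family of monomials of $R_I$, of weight at most $T-vr/k-O(1)$, that are independent on $W'$. Comparing pole orders shows that all these products are independent modulo the polynomial functions on $W_{j-1}$. Therefore
$$H_{W_j}(T)\ge H_{W_{j-1}}(T)+\sum_{r\ge1}H_{W'}\big(T-vr/k-O(1)\big).$$
The volume increases by at least $(k/v)u\omega^g=\omega^g\rho/v$.

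(c) Both $s=\beta_1$ and $n$ are nonconstant on $Z$. If $\mathbb C(Z)\ne\mathbb C(s)$, then $\operatorname{vol}Z\ge2/u=2k/\rho$.

Otherwise write $\alpha_1=Q(s)/P(s)$ in lowest terms, so that $n=\theta_1+s^kQ/P$. For each $j$, the function $n-\theta_j$ vanishes to order at least $k$ at some finite value of $s$. These $d$ values are distinct. The nonzero polynomial $P^2\,dn/ds$ has degree at most $k-1+\deg P+\deg Q$. Hence
$$\deg P+\deg Q\ge(d-1)(k-1).$$
Lemma 8, with $I=\{1\}$ and $G=P\alpha_1-Q$, gives
$$\operatorname{vol}Z\ge\max\Big(\frac k\rho+\frac{\deg P}v,\ \frac{\deg Q}v\Big).$$

Recall that $a/\rho+b/v\ge(\sqrt a+\sqrt b)^2$, and that $(1+\sqrt2)^2>5.8$. If $k\ge3$ and $d\ge4$, then $(d-1)(k-1)\ge2k$, and the average of the two terms exceeds $2.9k$. If $k=2$ and $\deg P\ge1$, the first term exceeds $5.8$. If $k=2$ and $\deg P=0$, we get $\max(2/\rho,(d-1)/v)\ge d+1$. ∎

## 6. Proof of Theorem 1 when $4k\ge d+\frac52\log d$

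We may take $k\ge2$ minimal subject to this inequality. Then $k=2$ for $d\le4$, and $k\le d-2$ for $d\ge4$. We use $\pi=\mathrm{id}$.

For $2\le h\le d+1$, Proposition 9 bounds the volume of an essential variety below by
$$\Phi(h)=\omega^{h-1}\min\big(1/u,\ 1+(d+1-h)\rho/v\big).$$
The function $\log\Phi$ is concave. Put $a=2/(5k)$ and $b=(4k)^{-d/(d+1)}$. Then $\Phi(d+1)=\omega^d\ge b^{-(d+1)}$, and
$$\Phi(2)=\min\Big(\frac{k^2}{\rho^2v},\ \frac{k(d\rho+1-2\rho)}{\rho v^2}\Big)\ge a^{-2}.$$
To check the last inequality, use $\rho^2v\le4/27$, $\rho v^2\le4/27$ and $d\rho\ge0.95k$. When $\rho\ge\frac12$, use also $d\rho+1-2\rho\ge2vd\rho$ and $\rho v\le\frac14$.

By concavity,
$$\Phi(h)^{-1/h}\le a^{\lambda_h}b^{1-\lambda_h}\le\lambda_ha+(1-\lambda_h)b,\qquad\lambda_h=\frac{2(d+1-h)}{h(d-1)}.\tag{2}$$

If $d\in\{2,3\}$, then $a\le b$. Take $t_1=\frac13$ and $t_h=b$ for $h\ge2$. The sum is below $0.97$, and Lemmas 6 and 7 with Proposition 5 finish the proof.

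Let $d\ge4$. Then $b\le a$, because $4k\le4(d-2)\le1.6^{d+1}$. If $\rho\le\frac45$, take $t_1=a$, as Proposition 9(c) allows. For $h\ge2$ let $t_h$ be the right side of (2). This sequence is nonincreasing.

If $\rho>\frac45$, then $\omega\ge25k/4$, so we may replace $b$ by $\frac34b$. We take $t_1=1/(2k)$. This adds $1/(10k)$ to the sum. It subtracts at least $1/(8k)$, since $\sum_h(1-\lambda_h)\ge d/2$ and $b\ge1/(4k)$.

In both cases $4k\sum t_h\le E(d,4k)$, where
$$E(d,y)=(d+1)y^{1/(d+1)}+\Lambda_d\big(1.6-y^{1/(d+1)}\big),$$
$$\Lambda_d=1+\sum_{h=2}^{d+1}\lambda_h=\frac{d+1}{d-1}\Big(2\sum_{h=1}^{d+1}\frac1h-3\Big).$$
It remains to show $E(d,4k)<4k$.

For fixed $k$ and $d\ge k+2$, both summands of $E(d,4k)$ increase with $d$. So the cases $d\le16$ follow from this table.

| $(d,k)$ | (4,2) | (7,3) | (10,4) | (13,5) | (16,6) |
|---|---|---|---|---|---|
| $E(d,4k)$ is below | 7.81 | 11.69 | 15.33 | 18.83 | 22.24 |

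Let $d\ge17$. Since $E(d,y)/y$ decreases in $y$, it suffices to treat $y=d+\frac52\log d$. Then $\log y\le\log d+0.36$.

The harmonic sum lies between $\log d+0.5$ and $\log d+0.67$. Hence $2\log d-2\le\Lambda_d\le2\log d-1$, and in particular $\log y\le\Lambda_d$. Using $e^z-1\le z/(1-z)$ for $0\le z<1$,
$$\begin{aligned}E(d,y)&=d+1+0.6\Lambda_d+(d+1-\Lambda_d)\big(y^{1/(d+1)}-1\big)\\&\le d+1+0.6\Lambda_d+\log y\ \le\ d+2.2\log d+0.76\ <\ y.\end{aligned}$$
This proves Theorem 1 in the stated range. ∎

## 7. Proof of Theorem 1 for quintics

Now $d=5$, $k=2$, $u=\rho/2$ and $\omega\ge8$.

### 7.1 The range $\rho\ge0.72$

Use $\pi=\mathrm{id}$. Here $u>v$, so Proposition 9 bounds $\operatorname{vol}(Z)^{-1/h}$ by
$$\max(\rho/4,\,1/5.8)\quad(h=1),\qquad uv^{1-1/h}\quad(2\le h\le5),\qquad(uv)^{5/6}\quad(h=6).$$
The bounds for $h\ge2$ decrease with $\rho$ in this range. We may therefore take
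$$(t_1,\dots,t_6)=\begin{cases}(0.191,\,0.191,\,0.155,\,0.148,\,0.148,\,0.148),&0.72\le\rho\le0.76,\\(0.25,\,0.187,\,0.147,\,0.137,\,0.137,\,0.137),&\rho>0.76.\end{cases}$$
The sums are $0.981$ and $0.995$, so Proposition 5 suffices.

### 7.2 The range $\rho<0.72$

Use $\pi=\beta$, and put
$$t=0.1856,\qquad\tau=0.0179,\qquad\text{so that}\quad5t+4\tau=0.9996.$$
Split $S$ into $O(B^{4\tau})$ parts according to the direction of the vector $\beta\in\mathbb R^5$. Since all $|\beta_i|\asymp U$, we can arrange that each ratio $\beta_i/\beta_1$ varies by $O(B^{-\tau})$ on each part.

Replace $S$ by one part. By Proposition 5 and Lemma 6, it suffices to prove that **every essential $Z$ is $t$-cuttable**.

### 7.3 Non-cylinders

We apply Lemma 7(a). For $h=1$ we have $\operatorname{vol}Z>5.5>1/t$. For $h\ge3$ we have $\operatorname{vol}(Z)^{-1/h}\le uv^{2/3}<0.163$. Since $t^{-2}<30$, the next lemma handles $h=2$.

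**Lemma 10.** *An essential surface $Z$ that is not a cylinder has $\operatorname{vol}Z\ge30$.*

*Proof.* Let $\beta_1,\beta_2$ be algebraically independent on $Z$. Let $W=\{G=0\}$ be the closure of its image in $V_{\{1,2\}}$. Then $\operatorname{vol}W\ge v\omega^2=1/(u^2v)\ge27$. So we may assume that $Z\to W$ is birational.

If $G$ contains a basis element other than $1,\alpha_i,\beta_i$, then $\deg G\ge\max(v,\min(2u,2v))\ge\frac12$. This gives $\operatorname{vol}Z\ge32$. We may therefore assume
$$G=c_1\alpha_1+c_2\alpha_2-A_1(\beta_1)-A_2(\beta_2),$$
where $c_1\ne0$ and the $A_i$ have ordinary degree at most $1$. Then $\mathbb C(Z)=\mathbb C(\beta_1,\beta_2)$, and for every $j$,
$$(c_1\beta_1^{-2}+c_2\beta_2^{-2})(n-\theta_j)=\sum_{i=1}^2\big(A_i(\beta_i)+c_i(\theta_i-\theta_j)\beta_i^{-2}\big).\tag{3}$$

For $j=3,4$, apply (D) with $J=\{1,2,j\}$. It gives a curve $\Gamma_j$ in the torus with coordinates $\beta_1,\beta_2$, along which $\beta_j$ vanishes. By (3), $n$ has at most a simple pole along $\Gamma_j$.

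Suppose $\alpha_j$ has a pole along $\Gamma_j$. If $n$ has no pole there, then neither does any element of $R_{\{1,2\}}$. If $n$ has a pole, then $\operatorname{ord}\alpha_j\le-3$, while elements of $R_{\{1,2\}}$ of weight at most $T$ have order at least $-T/v$.

Choose $i\in\{1,2\}$ with $\beta_i$ nonconstant on $\Gamma_j$. In either case, the monomials $\alpha_j^r\beta_i^s$ with $r>T/(3v)$ and $vr+us\le T$ are independent modulo the functions of weight at most $T$ on $W$. Hence $\operatorname{vol}Z\ge27+\frac49\omega>30$.

Otherwise $n-\theta_j$ vanishes to order at least $2$ along $\Gamma_j$, for both $j=3$ and $j=4$. Both partial derivatives of the right side of (3) then vanish on $\Gamma_j$. The first is a nonzero function of $\beta_1$ alone, so $\beta_1$ is constant on $\Gamma_j$. The second must then vanish identically. Thus $c_2=0$ and $A_2$ is constant.

Now $n=\theta_1+\beta_1^2(A_1+A_2)/c_1$ is a polynomial in $\beta_1$ of degree at most $3$. It has the three distinct critical values $\theta_1,\theta_3,\theta_4$, which is impossible. ∎

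### 7.4 Most cylinders

Proposition 9(b) gives $v\operatorname{vol}Z\ge\omega^{h-1}(1+(5-h)\rho)$. So the exponent in Lemma 7(b) is bounded as follows.

| $h$ | bound | maximised at $\rho=$ | maximum is below |
|---|---|---|---|
| 2 | $\frac43\rho v/(1+3\rho)$ | $1/3$ | 0.149 |
| 3 | $\frac9{16}\rho v\,(3/(1+2\rho))^{1/2}$ | $(\sqrt{13}-1)/6$ | 0.176 |
| 4 | $\frac8{15}\rho v\,(4/(1+\rho))^{1/3}$ | $(\sqrt{19}-2)/5$ | 0.1855 |

If $h=5$, Lemma 8 shows that the ideal of $Z$ is generated by a polynomial $G(\beta)$. If $G$ is not linear, then $\operatorname{vol}Z\ge2u\omega^5$. The exponent is then at most $\frac{25}{24}(5/2)^{1/4}/8<0.164$.

Two cases remain: $G$ linear, and $Z=V$. They require a better choice of monomials.

### 7.5 Types

Regard a nonzero $F\in R_{\{1,\dots,5\}}$ as an element of $\mathbb C[n,\beta_i^{\pm1}]$. Let $e$ be its degree in $n$, and let $M$ be the total degree of the coefficient of $n^e$. Define its *type* to be
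$$(a,b)=(2e,\ 2e+M).$$
Types add under multiplication. The function $n$ has type $(2,2)$. Nonzero linear forms in $\alpha$ have type $(2,0)$, and those in $\beta$ have type $(0,1)$. A monomial of type $(a,b)$ has weight $(va+\rho b)/2$.

Filter the ring by type, ordered lexicographically. Each graded piece has a basis of monomials in the original integer coordinates. By §5, for even $a\ge0$ its dimension is
$$D(a,b)=\#\Big\{m\in\mathbb Z^5:\ \sum m_i=b-a,\ \ 2\sum\lceil m_i^-/2\rceil\le a\Big\}.$$
This is zero for $b<0$. For $b\ge0$,
$$D(a,b)=\frac{\Psi(a,b)}{24}+O\big((a+b+1)^3\big),\qquad\Psi=a^4+16a^3b+36a^2b^2+16ab^3+b^4.\tag{4}$$

To prove (4), drop the ceilings, which affects only the error term. Count the vectors with $\sum m_i^-=a'$ and $\sum m_i^+=b'$ according to their signs. For $a',b'>0$ the main term is
$$\tfrac56(a'^3+6a'^2b'+6a'b'^2+b'^3)=\tfrac1{24}(\partial_a+\partial_b)\Psi(a',b').$$
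For $a'b'=0$ it is $\Psi(a',b')/24$. Summing along $b'-a'=b-a$, with $a'\le a$, gives (4).

We shall use one elementary inequality. If $N$ distinct terms are chosen from a family of terms with orders $|\mathbf r|$, then for every $s$,
$$\sum_{\text{chosen}}|\mathbf r|\ \ge\ Ns-\sum_{\text{all}}(s-|\mathbf r|)^+.\tag{5}$$

### 7.6 The case of linear $G$

Put $b_0(a)=1.4-0.9a$. Consider the types with $0\le a\le T$ and $0\le b\le Tb_0(a/T)$.

In each graded piece choose monomials forming a basis modulo the multiples of the linear part of $G$. There are $D(a,b)-D(a,b-1)$ of them. Comparing leading types shows that together they are independent on $Z$.

By (4) and partial summation, their number is $N\sim J_0T^5/48$. The sums of their $a$'s and of their $b$'s are asymptotic to $J_1T^6/48$ and $J_2T^6/48$. Here
$$J_0=\int_0^1\Psi(a,b_0)\,da=15.78342,\qquad J_1=\int_0^1a\,\Psi(a,b_0)\,da=9.3140\ldots,$$
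$$J_2=\int_0^1\Big(b_0\Psi(a,b_0)-\int_0^{b_0}\Psi(a,b)\,db\Big)da=9.3220\ldots.$$
For large $T$ the total weight is therefore below $4.662\,T^6/48$.

Expand as in Lemma 7(b), in terms $n^jy^{\mathbf r}$ with $j\le T/2$ and four variables $y$. By (5) with $s=2T$, the determinant has valuation at least
$$2TN-(1+o(1))\frac T2\cdot\frac{(2T)^5}{120}\ \sim\ (2J_0-6.4)\frac{T^6}{48}$$
at each $\ell\mid q$. Since $t(2J_0-6.4)>4.67$, the determinant vanishes. So $Z$ is $t$-cuttable.

### 7.7 The case $Z=V$

Take $\Delta_V=\mathrm N\beta$, and let
$$\Omega=\{(a,b):\ 0\le a\le1,\ \ 0\le b\le(5-3a)/4\}.$$
Use monomial bases of all the graded pieces with type in $T\Omega$. Direct integration gives
$$I_0=\iint_\Omega\Psi=\frac{36049}{10240},\qquad I_1=\iint_\Omega a\Psi=\frac{64211}{30720},$$
$$I_2=\iint_\Omega b\Psi=\frac{259069}{122880},\qquad I_3=\iint_\Omega(a+b)^5=\frac{9415}{8192}.$$

There are $N\sim I_0T^6/48$ monomials. Put $\Theta=T^7/48$. Since $\rho<0.72$, their total weight is asymptotic to
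$$\tfrac12(vI_1+\rho I_2)\,\Theta<1.0517\,\Theta.\tag{6}$$

Let $\mathcal D\in\mathbb Z$ be their determinant at $N$ points of $S$ whose $\beta$'s agree modulo $q$ and have norm prime to $q$. Let $\beta^*$ belong to one of these points. Define $\lambda$ and $y=(y_2,\dots,y_5)$ by
$$\beta_1=\beta_1^*\lambda,\qquad\beta_i=\beta_i^*\lambda(1+y_i)\quad(2\le i\le5).$$
A monomial of type $(2e,2e+M)$ is homogeneous of degree $M$ in the $\beta_i$ once $\alpha$ is eliminated. So it has an expansion
$$\lambda^M\sum_{j\le e}\ \sum_{\mathbf r\in\mathbb Z_{\ge0}^4}c_{j,\mathbf r}\,n^jy^{\mathbf r}.\tag{7}$$

**Divisibility.** Let $\ell\mid q$. Since $B$ is large, $\ell$ does not divide the discriminant of $K$. Work in a finite extension of $\mathbb Q_\ell$ containing all the conjugates. The coefficients in (7) are integral there, and $\lambda-1$ and the $y_i$ are divisible by $\ell$.

Take $T$ to be an integer, and multiply each row by the unit $\lambda^T$. For the terms in (7),
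$$0\le j\le T/2,\qquad0\le M+T\le\tfrac94T-\tfrac72j.$$
Each column therefore expands in terms $n^j(\lambda-1)^{r_1}y^{\mathbf r}$ with $r_1\le\frac94T-\frac72j$. Such a term has valuation at least $r_1+|\mathbf r|$.

For $\frac12\le s\le\frac94$, summing over all these terms gives
$$\sum(sT-r_1-|\mathbf r|)^+\sim\frac{T^7}{720}\int_0^{1/2}\Big(s^6-\big((s-\tfrac94+\tfrac72z)^+\big)^6\Big)dz=\Big(\frac{s^6}{30}-\frac{2(s-\frac12)^7}{735}\Big)\Theta.$$
Apply (5) with threshold $sT$, where $s=1.78$. Since
$$I_0s-\frac{s^6}{30}+\frac{2(s-\frac12)^7}{735}=5.2214\ldots,$$
the valuation of $\mathcal D$ at $\ell$ is at least $5.221\,\Theta$ for large $T$. As $q\ge B^t$,
$$\mathcal D=0\qquad\text{or}\qquad|\mathcal D|\ge B^{0.969\,\Theta}.\tag{8}$$

**Size.** Over $\mathbb C$ we have $|\lambda|\asymp1$, $y_i\ll B^{-\tau}$ and $c_{j,\mathbf r}\ll U^M$. We may truncate (7) at a large fixed order, with negligible remainder.

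Since $X\ge B^{40\tau}$, the term indexed by $(j,\mathbf r)$ is
$$\ll X^eU^MB^{-\tau(40(e-j)+|\mathbf r|)}.$$
Here $X^eU^M=(X/U^2)^{a/2}U^b\le B^{(va+\rho b)/2}$. In a nonzero term of the multilinear expansion of $\mathcal D$, the $N$ columns use distinct triples $(j,M,\mathbf r)$.

Put $\kappa=1.38$ and
$$L(j,M)=\begin{cases}\kappa(4j+M),&2j+M\ge0,\\ \kappa|M|+20(2j+M),&2j+M<0.\end{cases}$$
This function is continuous in $j$, with slope at most $40$. Hence, for $j\le e$,
$$40(e-j)+|\mathbf r|\ \ge\ L(e,M)-\big(L(j,M)-|\mathbf r|\big)^+.\tag{9}$$

Sum (9) over the columns. For each column $L(e,M)=\kappa(a+b)$, so the first terms on the right total $\sim\kappa(I_1+I_2)\Theta$.

Because the triples are distinct, the subtracted terms total at most the sum over all possible triples. For fixed $(j,M)$, the sum over $\mathbf r$ is $(L^+)^5/120+O(T^4)$. There are two ranges.

- If $2j+M\ge0$, then $(2j,2j+M)\in T\Omega$. These pairs contribute $\sim\kappa^5I_3\Theta/5$.
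- If $2j+M<0$, then $-T\le M<0$. These pairs contribute at most
$$(1+o(1))\int_0^T\frac{(\kappa z)^6}{720\cdot40}\,dz\sim\frac{\kappa^6}{4200}\Theta.$$

Now
$$\kappa(I_1+I_2)-\frac{\kappa^5I_3}5-\frac{\kappa^6}{4200}=4.6418\ldots.$$
Together with (6), this gives, for a large fixed $T$,
$$|\mathcal D|\ll_TB^{(1.0517-4.641\tau)\Theta}\le B^{0.9687\,\Theta}.$$

By (8), $\mathcal D=0$ for large $B$. Thus $V$ is $t$-cuttable. This was the last case, so Theorem 1 is proved. ∎
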